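\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{I1}{Theorem \ref{normal}}
\newtheorem*{I2}{Theorem \ref{smooth}}
\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Capa}{Cap}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\lra}{\longrightarrow}

\title{Equidistribution of subvarieties in polarized dynamical systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
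Let $f$ be a polarized endomorphism of a normal complex projective variety $X$, with Green current $T$. We show that the normalized preimages of a complete intersection of codimension $p$ converge to $T^p$ whenever it meets every totally invariant subvariety in the expected dimension. When $X$ is smooth, we prove the corresponding statement for all subvarieties. This extends the equidistribution conjecture of Dinh and Sibony, recently proved for projective space, to polarized systems with arbitrary normal singularities.
\end{abstract}

\maketitle

The solutions of $z^{2^n}=a$ spread out evenly along the unit circle as $n$ grows, unless $a$ is $0$ or $\infty$. These two points fail because each is its own only preimage. Brolin (\cite{Brolin}), Lyubich (\cite{Lyubich}), and Freire, Lopes, and Ma\~n\'e (\cite{FLM}) showed that the same picture holds for every rational map of degree at least two: the preimages of a point equidistribute unless the point lies in a finite totally invariant set.

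Now let $f$ be an endomorphism of $\bP^k$ of algebraic degree $d>1$, with Green current $T$, and let $H$ be a subvariety of codimension $p$. Dinh and Sibony (\cite[Conjecture 1.4]{DS08}) conjectured that
\begin{equation}\label{conj}
\lim_{n\to\infty} d^{-pn}(f^n)^*[H]=(\deg H)\,T^p
\end{equation}
as soon as $H$ meets each component of each totally invariant algebraic set properly. For points, this comes from work of Forn\ae ss and Sibony (\cite{FS}), Briend and Duval (\cite{BD}), and Dinh and Sibony (\cite{DS03}). For hypersurfaces it was proved in \cite{DS08}, following Favre and Jonsson (\cite{FJ}) and Guedj (\cite{Guedj}). In intermediate codimension, Russakovskii and Shiffman (\cite{RS}) treated linear spaces outside a pluripolar set, Dinh and Sibony (\cite{DS09}) treated generic maps, and Ahn (\cite{Ahn}) obtained further cases. Liu, Yang, and You (\cite{LYY}) have recently proved \eqref{conj} for all $p$, with an exponential rate.

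The Green current exists for every \emph{polarized} system, that is, for every endomorphism $f$ of a projective variety $X$ with an ample line bundle $L$ such that $f^*L\cong L^{\otimes d}$ (see \cite{Zhang}). So the question of Dinh and Sibony makes sense for all such systems. Here the case of points goes back to \cite{DS03, DS08}. For $1<p<\dim X$, the general results that we know of concern members of a family outside a pluripolar set of parameters (\cite{DS06}) or non-pluripolar currents (\cite{AV}), and they assume that $X$ is smooth.

The problem does not reduce to the case of projective space. Fakhruddin (\cite{Fak}) has shown that $f$ extends to some $\bP^N\supset X$, but weak convergence of cycles in $\bP^N$ says nothing about their intersections with $X$. Moreover, the totally invariant subvarieties of $\bP^k$ are linear (\cite{LM, MY}), while those of $X$ may be singular and may lie in the singular locus of $X$. In this paper, we solve the problem by an induction that allows all of these singularities.

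\subsection{Statements of the main theorems}

Let $(X,f,L)$ be a polarized system over $\bC$ with $d>1$ and $X$ normal. An irreducible closed set $E\subset X$ is \emph{exceptional} if $f^{-\ell}(E)=E$ for some $\ell\ge1$; we allow $E=X$. For $1\le p\le\dim X$, a closed set $Z\subset X$ is \emph{$p$-admissible} if, for every exceptional $E$, the set $Z\cap E$ is empty or has codimension at least $p$ in $E$.

\begin{I1}
Let $D_i\in|L^{\otimes a_i}|$ for $1\le i\le p$, and suppose that $D_1\cap\dots\cap D_p$ is $p$-admissible. Then
$$\lim_{n\to\infty}d^{-pn}\,[(f^n)^*D_1\cdots(f^n)^*D_p]=a_1\cdots a_p\,T^p.$$
\end{I1}

For subvarieties that are not complete intersections, the limit has to depend on the cohomology class, as the fibers of $\bP^1\times\bP^1$ show. On a smooth variety, it depends on nothing else.

\begin{I2}
Suppose that $X$ is smooth. Let $H$ be a $p$-admissible subvariety of pure codimension $p$, and let $\alpha$ be a smooth closed real $(p,p)$-form in the class of $H$. Then
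$$\lim_{n\to\infty}d^{-pn}(f^n)^*([H]-\alpha)=0.$$
In particular, if $H$ has class $\lambda\,c_1(L)^p$, then $d^{-pn}(f^n)^*[H]$ tends to $\lambda T^p$.
\end{I2}

Taking $X=\bP^k$ recovers \eqref{conj}. We do not use \cite{LYY}, and we do not obtain a rate of convergence. For a subvariety of a singular $X$ that is not a complete intersection, we prove only that every limit is bounded by a multiple of $T^p$ (Corollary \ref{weil}).

\subsection{Outline of the paper} The sections are the following.

\ref{notation} - Notation and terminology.

\ref{green} - Green currents and proximity integrals.

\ref{prelim} - Preliminaries from local algebra and pluripotential theory.

\ref{main} - Main results: \ref{typical} - Typical orbits; \ref{flat} - Superattracting subvarieties; \ref{capacity} - Convergence in capacity; \ref{tails} - Removing the truncation; \ref{proofs} - Proofs of the main theorems.

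\ref{counter} - A counterexample.

\ref{apps} - Applications and further questions.

\medskip

Suppose that $Z$ is cut out by sections $s$ of $L^{\otimes a}$, and put $u_n=(ad^n)^{-1}\log\|s\circ f^n\|$. Both theorems follow from
\begin{equation}\label{goal}
\lim_{n\to\infty}\int(-u_n)(T+dd^cu_n)^q\wedge\omega^{\dim X-q}=0\qquad(0\le q<p),
\end{equation}
where $\omega$ is a K\"ahler form. We first prove this with $u_n$ truncated from below, by induction on $\dim X$ and on $q$. The induction on $q$ shows that any limit of the measures in \eqref{goal} is dominated by $T^q\wedge\omega^{\dim X-q}$. Thus we need only consider points that are typical for that measure. A typical orbit either stays reasonably far from every proper subvariety, or approaches an exceptional subvariety $E$ very quickly. In the first case we use an estimate for super-potentials from \cite{DS09}. In the second, the induction hypothesis on $E$ and a minimum principle show that the integrand vanishes to infinite order along $E$.

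To remove the truncation, we pull back by a fixed iterate until most multiplicities are small compared with the degree, and then apply an inequality whose constant does not depend on the iterate. This device is Siegel's (\cite{Siegel}). It was applied to orbits on $\bP^1$ by Silverman (\cite{Sil}) and by Szpiro and Tucker (\cite[Lemmas 4.1 and 4.2]{ST}), with Roth's theorem as the inequality. Our use of Jacobians and volumes follows \cite{FS, FJ, Guedj}, and the averaging arguments in the Zariski topology are of the kind found in \cite{Dinh, Gignac}.

\section{Notation and terminology}\label{notation}

Throughout the paper:
\begin{itemize}
\item $X$ is a normal irreducible complex projective variety of dimension $k\ge1$;
\item $f:X\lra X$ is a morphism and $L$ is ample, with $f^*L\cong L^{\otimes d}$ and $d>1$;
\item $X$ is embedded in $\bP^N$ by a power of $L$, and $\dist$ is the Fubini--Study distance;
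\item $\omega$ is the multiple of the Fubini--Study form that represents $c_1(L)$ on $X$, and degrees are taken with respect to $L$;
\item $dd^c$ is normalized so that $dd^c\log|z|=\delta_0$ on $\bC$;
\item closed sets are Zariski closed, and $A$ and $C$ are positive constants that may change from line to line.
\end{itemize}

The map $f$ is finite of degree $d^k$. Since $X$ is normal, $f$ is open, and each component of the preimage of an irreducible set maps onto that set. Let $m_n(x)$ be the local degree of $f^n$ at $x$. It is multiplicative along orbits and Zariski upper semicontinuous, and its sum over any fiber is $d^{kn}$. Preimages are always counted with this multiplicity. For irreducible $Z$, we write $m_n(Z)$ for the generic value of $m_n$ on $Z$.

Let $Z$ be irreducible of codimension $\kappa$ and let $Z'$ be a component of $f^{-n}(Z)$. By the projection formula, the proportion of the preimages of a general point of $Z$ that lie on $Z'$ is
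\begin{equation}\label{proportion}
\frac{m_n(Z')\deg Z'}{d^{\kappa n}\deg Z}.
\end{equation}
If $\fa$ is primary to the maximal ideal of $\cO_{X,Z}$, then Samuel multiplicities satisfy
\begin{equation}\label{samuel}
e((f^n)^*\fa;Z')=m_n(Z')\,e(\fa;Z).
\end{equation}
This is the projection formula for the completed local rings, which are domains because $X$ is normal.

There are only finitely many exceptional subvarieties (\cite{DS08, MZ}), and $f$ permutes them. Hence the preimage of a $p$-admissible set is $p$-admissible. We say that an exceptional $E\ne X$ with $f^{-1}(E)=E$ is {\bf superattracting} if for every $M$ there is a $j$ such that $(f^j)^*\fm\subset\fm^M$, where $\fm$ is the maximal ideal of $\cO_{X,E}$.

\begin{lemma}\label{normalization}
Let $E$ be irreducible with $f^{-1}(E)=E$, let $\iota:\widehat E\lra E$ be the normalization, and let $\widehat f$ be the lift of $f|_E$. Then $\iota$ maps exceptional subvarieties for $\widehat f$ to exceptional subvarieties for $f$.
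\end{lemma}
\begin{proof}
Suppose that $\widehat f^{-\ell}(E')=E'$, and that $f^\ell(x)=\iota(y)$ with $y\in E'$. Choose $y_n\to y$ such that each $\iota(y_n)$ is a smooth point of $E$. Since $f$ is open and $f^{-1}(E)=E$, there are $x_n\to x$ in $E$ with $f^\ell(x_n)=\iota(y_n)$. Any lift of $x_n$ to $\widehat E$ is sent to $y_n$ by $\widehat f^\ell$. A limit point of these lifts lies over $x$ and is sent to $y$, so it belongs to $E'$. Thus $x\in\iota(E')$.
\end{proof}

\section{Green currents and proximity integrals}\label{green}

Write $d^{-1}f^*\omega=\omega+dd^cg_1$ with $g_1$ smooth. Then
$$\omega_n:=d^{-n}(f^n)^*\omega=\omega+dd^cg_n,\qquad g_n=\sum_{l<n}d^{-l}g_1\circ f^l.$$
The $g_n$ converge uniformly to a function $g$, which is H\"older continuous because $f$ is Lipschitz. The {\bf Green current} is $T=\omega+dd^cg$. It is the curvature of the canonical metric $\|\cdot\|$ on $L$, for which $f^*L\cong L^{\otimes d}$ is an isometry.

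Integrals are computed on a resolution of $X$, and currents on $X$ are regarded as currents on $\bP^N$. A function $v$ is {\bf $T$-psh} if $v+g$ is $\omega$-plurisubharmonic, and we then write $T_v=T+dd^cv$. We use the standard properties of products of currents with continuous potentials, including the Chern--Levine--Nirenberg inequalities (see \cite[Chapter III]{Dem}).

\begin{lemma}\label{fmt}
Let $\Theta$ be a product of $q$ smooth closed semipositive $(1,1)$-forms on a resolution $Y$ of $X$. Put $r=k-q$ and $|\Theta|=\int\Theta\wedge\omega^r$. Let $v\le0$ be $T$-psh. Then, for $0\le l\le n$ and $0\le b\le r$, we have
$$d^{-qn}\int(-v\circ f^l)\,(f^n)^*\Theta\wedge\omega^b\wedge\omega_n^{r-b}\le C_0|\Theta|\,d^l+C(v,\Theta),$$
where $C_0$ depends only on $f$ and $\omega$.
\end{lemma}
\begin{proof}
The current $dd^c(v\circ f^l)$ is a difference of two positive closed currents of class $d^lc_1(L)$, and $|(f^n)^*\Theta|=d^{qn}|\Theta|$. By Stokes' theorem, replacing one factor $\omega$ with $\omega_n$ changes the left-hand side by at most $2\|g_n\|_\infty|\Theta|d^l$. When $b=0$, the left-hand side equals $\int(-v_{[n-l]})\,\Theta\wedge\omega^r$, where
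$$v_{[m]}(x)=d^{-km}\sum_{f^m(y)=x}v(y).$$
The functions $v_{[m]}$ are $T$-psh and nonpositive. The numbers $\int v_{[m]}\omega^k=\int v\,\omega_m^k$ are bounded, again by Stokes' theorem. Hence the $v_{[m]}$ are bounded in $L^1(Y)$.
\end{proof}

For the rest of the paper, $s$ is a finite family of sections of $L^{\otimes a}$ whose common zero set $Z$ has codimension at least $p$. We scale $s$ so that $\|s\|^2=\sum\|s_i\|^2\le1$, and we put
$$u=a^{-1}\log\|s\|,\qquad u_n=d^{-n}u\circ f^n,\qquad \varphi_n^t=\max(u_n,-t).$$
These functions are $T$-psh, and $\varphi_n^t$ is continuous.

Let $S$ be the restriction of $T_u$ to $X\setminus Z$, and let $S_n=d^{-n}(f^n)^*S$. Take a log resolution $Y$ on which the ideal generated by $s$ becomes $\cO(-\sum b_lF_l)$. Then $aS$ is the pullback to $Y$ of a Fubini--Study form, so it is smooth and semipositive there. The Poincar\'e--Lelong formula gives
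\begin{equation}\label{PL}
dd^c(uS^q)=S^{q+1}-T\wedge S^q+a^{-1}\sum b_l[F_l]\wedge S^q.
\end{equation}
When we push this forward to $X$, the last term vanishes if $q<p-1$, for reasons of dimension. In particular, $S^q$ has mass $\deg X$ for all $q<p$. If $q=p-1$, the last term becomes $a^{-p}\sum e(s;H')[H']$, where $H'$ runs over the components of $Z$ of codimension $p$. More precisely, for $F_l$ mapping onto $H'$, let $\delta_l$ be the integral of $(aS)^{p-1}$ over a general fiber of $F_l\lra H'$. Then $\delta_l$ is a nonnegative integer, and (see \cite[Section 4.3]{Fulton})
\begin{equation}\label{segre}
\sum_{F_l\to H'}b_l\delta_l=e(s;H').
\end{equation}

For a continuous $T$-psh function $\varphi\le0$, we put
$$N_q(\varphi)=(-\varphi)\sum_{l=0}^qT_\varphi^l\wedge T^{q-l},\qquad\text{so that}\qquad dd^cN_q(\varphi)=T^{q+1}-T_\varphi^{q+1}.$$

\begin{lemma}\label{bounded}
For $q<p$, we have $\limsup_m\int N_q(\varphi_m^t)\wedge\omega^{k-q}\le C$, with $C$ independent of $t$.
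\end{lemma}
\begin{proof}
By Stokes' theorem, replacing $\omega$ with $T$ changes the integral by an amount that is bounded independently of $m$ and $t$. The new integral is $d^{-m}\int N_q(\psi)\wedge T^{k-q}$, where $\psi=\max(u,-td^m)$. For $l\le q$, the measures $T_\psi^l\wedge T^{k-l}$ and $S^l\wedge T^{k-l}$ have the same mass and agree on $\{u>-td^m\}$. Therefore
$$\int(-\psi)T_\psi^l\wedge T^{k-l}\le\int(-u)S^l\wedge T^{k-l}<\infty,$$
and the new integral tends to zero.
\end{proof}

For a Borel set $B$, let $\Capa_q(B)$ be the supremum of $\int_BT_\psi^q\wedge\omega^{k-q}$ over all continuous $T$-psh functions with $-1\le\psi\le0$. We will study the property
\begin{equation*}\tag{$C_q$}
\lim_{n\to\infty}\Capa_q(\{u_n<-\epsilon\})=0\quad\text{for every }\epsilon>0.
\end{equation*}

\begin{lemma}\label{cap}
{\rm(a)} Suppose that $(C_q)$ holds, and fix $t$. Then
$$\int(-\varphi_n^t)\,T_{\psi_1}\wedge\dots\wedge T_{\psi_q}\wedge\omega^{k-q}\lra0$$
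uniformly for $\psi_i$ in a uniformly bounded family of continuous $T$-psh functions. The same holds on compact subsets of a ball in $X_\reg$, with $dd^c\psi_i$ in place of $T_{\psi_i}$ and the $\psi_i$ plurisubharmonic on the ball. Moreover, $T_{\varphi_n^t}^{q+1}\to T^{q+1}$.

{\rm(b)} If $\int(-\varphi_n^1)T_{\varphi_n^1}^q\wedge\omega^{k-q}\to0$, then $(C_q)$ holds.
\end{lemma}
\begin{proof}
For (a), we average and rescale the $\psi_i$ to bound the product by $CT_\psi^q$ with $-1\le\psi\le0$. In the local case we first extend the $\psi_i$ to $X$ by the usual gluing, which is possible because $\omega=T_{-g}$ is K\"ahler on the ball. The last assertion holds because the mass of $N_q(\varphi_n^t)$ tends to zero.

For (b), let $\varphi=\varphi_n^1$, let $-1\le\psi\le0$, and let $0<\epsilon<1/2$. The set $\{\varphi<\epsilon\psi-\epsilon\}$ lies between $\{\varphi<-2\epsilon\}$ and $\{\varphi<-\epsilon\}$. The comparison principle on this set gives
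$$\epsilon^q\Capa_q(\{u_n<-2\epsilon\})\le\int_{\{\varphi<-\epsilon\}}T_\varphi^q\wedge\omega^{k-q},$$
and the right-hand side tends to zero.
\end{proof}

\section{Preliminaries from local algebra and pluripotential theory}\label{prelim}

Let $V\subset X$ be irreducible of codimension $\kappa\ge1$, and let $\fm$ be the maximal ideal of $\cO_{X,V}$. For nonzero $\gamma\in\fm$, let $e(\gamma)$ be the multiplicity of $\cO_{X,V}/(\gamma)$. This is the multiplicity of the divisor of $\gamma$ at a general point of $V$. Let $\ord(\gamma)$ be the largest $M$ such that $\gamma\in\fm^M$.

Part (a) below is the inequality of Teissier and of Rees and Sharp for mixed multiplicities (\cite{ReesSharp}), applied to a general element of $\fa$. Part (b) is Izumi's theorem in the form given by Rees (\cite{Rees}). It applies because $\cO_{X,V}$ is analytically irreducible.

\begin{theorem}\label{algebra}
{\rm(a)} Every $\fm$-primary ideal $\fa$ contains an element $\gamma\ne0$ with $e(\gamma)^\kappa\le e(\fa)\,e(\fm)^{\kappa-1}$.

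{\rm(b)} There is a constant $C$, depending on $V$, such that $e(\gamma)\le C\ord(\gamma)$ for all nonzero $\gamma\in\fm$.
\end{theorem}

\begin{lemma}\label{skoda}
If $M>e(\gamma)$, then $|\gamma|^{-2/M}\omega^k$ is integrable near a general point of $V$.
\end{lemma}
\begin{proof}
Work in an affine chart around such a point $x$, and let $\pi$ be a general linear projection to $\bC^k$. It is finite on the germ $(X,x)$. The norm $\gamma'$ of $\gamma$ under this germ vanishes to order $e(\gamma)$ at $\pi(x)$, so $|\gamma'|^{-2/M}$ is locally integrable by Weierstrass preparation. Since $|\gamma'\circ\pi|\le C|\gamma|$, the function $|\gamma|^{-2/M}$ is integrable for the pullback of Lebesgue measure. Finitely many such pullbacks together dominate $\omega^k$.
\end{proof}

The next result is the logarithmic bound of Dinh and Sibony for super-potentials (\cite[Lemma 3.2.10]{DS09}), applied to the two currents in $dd^cR$.

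\begin{theorem}\label{super}
Let $R$ be a strongly positive $(q,q)$-current on $\bP^k$ of mass at most $1$, where $q<k$. Suppose that $dd^cR$ is a difference of two positive closed currents of mass at most $1$. Then
$$\langle R,Q\rangle\le C(1+\log^+\|Q\|_\infty)$$
for every smooth positive closed $(k-q,k-q)$-form $Q$ of mass $1$, where $C$ depends only on $k$.
\end{theorem}

\begin{cor}\label{dominated}
With $R$ as above, let $\beta$ be a smooth form such that $\beta\le Q$ for some positive closed current $Q$ of mass $1$. Then $\langle R,\beta\rangle\le C(1+\log^+\|\beta\|_{C^1})$.
\end{cor}
\begin{proof}
Average over automorphisms of $\bP^k$ within distance $\theta$ of the identity, as in \cite[Proposition 2.1.6]{DS09}. This gives $\beta_\theta\le Q_\theta$, with $\|Q_\theta\|_\infty\le C\theta^{-A}$ and $\|\beta-\beta_\theta\|_\infty\le C\theta\|\beta\|_{C^1}$. Take $\theta=(2+\|\beta\|_{C^1})^{-1}$.
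\end{proof}

We also need a minimum principle. It rests on the familiar fact that the Monge--Amp\`ere energy varies plurisubharmonically in families.

Write $k=e+\kappa$ with $\kappa\ge1$. Let $U\subset X$ be open, and let $(z,y):U\lra B^e\times B^\kappa$ be a finite proper holomorphic map of degree at most $\Delta$ onto a product of unit balls. Suppose that $z$ maps $U_0=\{y=0\}$ biholomorphically onto $B^e$. Put $\beta_z=dd^c|z|^2$, $\beta_y=dd^c|y|^2$, and $U'=\{|z|<1/2,\ |y|<1/2\}$.

\begin{lemma}\label{minimum}
Let $G$ be a continuous plurisubharmonic function on $U$ with $|G|\le1$. Let $G_0$ be the function of $z$ alone that agrees with $G$ on $U_0$, and suppose that $|G-G_0|\le\delta\le1$. Let $t\ge1$, and let $v_m$ be continuous plurisubharmonic functions with $G-t\le v_m\le G$. Assume that
\begin{enumerate}
\item[(a)] $(dd^cv_m)^q\to(dd^cG)^q$;
\item[(b)] if $q\le e$, then for each compact $K\subset U_0$ we have
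$$\int_K(G-v_m)\,dd^c\psi_1\wedge\dots\wedge dd^c\psi_q\wedge\beta_z^{e-q}\lra0,$$
uniformly for $\psi_i$ in a uniformly bounded family of continuous plurisubharmonic functions on $U_0$.
\end{enumerate}
Then, with $C$ depending only on $k$, we have
$$\limsup_{m\to\infty}\int_{U'}(G-v_m)(dd^cv_m)^q\wedge(\beta_z+\beta_y)^{k-q}\le C\Delta\,t^{q+1}\delta.$$
\end{lemma}
\begin{proof}
The terms $\beta_z^l\wedge\beta_y^{k-q-l}$ that occur have $l\ge e-q$. If $l>e-q$, then $(dd^cG_0)^q\wedge\beta_z^l=0$. Integrating by parts against cutoff functions of $(z,y)$, we find that $(dd^cG)^q\wedge\beta_z^l\wedge\beta_y^{k-q-l}$ has mass at most $C\Delta\delta$ near the closure of $U'$. By (a), such a term contributes at most $C\Delta t\delta$.

There remains the term $l=e-q$, when $q\le e$. Put
$$\Gamma=G_0+\delta,\qquad\tau=16t(|z|^2-\tfrac12),$$
$$\widetilde\Gamma=\max(\Gamma,\Gamma+\tau),\qquad\widetilde v=\max(v_m,\Gamma+\tau).$$
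Then $0\le\widetilde\Gamma-\widetilde v\le\Gamma-v_m$. We have $\widetilde\Gamma=\widetilde v$ where $|z|^2\ge1/2$, and $\widetilde\Gamma=\Gamma\ge G$ and $\widetilde v=v_m$ where $|z|<1/2$. Consider the positive current
$$P=(\widetilde\Gamma-\widetilde v)\sum_{l=0}^q(dd^c\widetilde v)^l\wedge(dd^c\widetilde\Gamma)^{q-l}\wedge\beta_z^{e-q}.$$
Since $\widetilde\Gamma$ depends only on $z$, we have $dd^cP=-(dd^c\widetilde v)^{q+1}\wedge\beta_z^{e-q}\le0$. The map $y$ is proper on the support of $P$, so $y_*P$ is a nonnegative superharmonic function on $B^\kappa$.

Let $\rho$ be a smooth radial probability measure with compact support in $B^\kappa$ that is positive on $\{|y|\le1/2\}$. Let $\rho_\epsilon$ be its image under $y\mapsto\epsilon y$. For $0<\epsilon<1$, superharmonicity gives
$$\int P\wedge y^*\rho\le\int P\wedge y^*\rho_\epsilon.$$
The positive closed currents $y^*\rho_\epsilon$ have locally bounded mass, by the Chern--Levine--Nirenberg inequalities. Any limit as $\epsilon\to0$ is supported on $U_0$, so it is a multiple of $[U_0]$. Testing against forms in $z$ shows that the multiple is the degree of $(z,y)$. All the potentials in $P$ are continuous, so we obtain
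$$\int P\wedge y^*\rho\le\Delta\int_{U_0\cap\{|z|^2\le1/2\}}(\delta+G-v_m)\sum_{l=0}^q(dd^c\widetilde v)^l\wedge(dd^c\widetilde\Gamma)^{q-l}\wedge\beta_z^{e-q}.$$
By (b), the right-hand side is at most $C\Delta t^q\delta+o(1)$. A constant multiple of the left-hand side bounds the remaining term.
\end{proof}

\section{Main results}\label{main}

For each closed $W\ne X$, choose sections of a power of $L$ that generate the ideal of $W$, and define $u^W$ and $u^W_n$ from them as in Section \ref{green}. We put $u^\emptyset=0$. Call two nonpositive functions \emph{comparable} if each is at most a positive multiple of the other plus a constant. By the {\L}ojasiewicz inequality, $u^W$ is comparable to $\min(0,\log\dist(\cdot,W))$ when $W\ne\emptyset$.

Define $J_n\ge0$ by $(f^n)^*\omega^k=J_n^2\,\omega^k$. Fix a nonempty closed set $\Sigma\ne X$ outside of which $f$ is an \'etale map between smooth varieties. The function $J_1$ is semialgebraic, continuous, and positive off $\Sigma$, so $\log J_1\ge Au^\Sigma-C$. Since the derivative of $f$ is bounded, we obtain
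\begin{equation}\label{jac}
\log J_n\ge A\sum_{l<n}u^\Sigma\circ f^l-Cn,\qquad(f^n)^*\omega\ge C^{-n}J_n^2\,\omega.
\end{equation}
The functions $h_n=\sum_{l<n}d^{l-n}u_l^\Sigma$ are $T$-psh, and the first inequality reads $\log J_n\ge Ad^nh_n-Cn$.

\subsection{Typical orbits}\label{typical}

Fix $q$, put $\sigma=T^q\wedge\omega^{k-q}$, and fix a nonprincipal ultrafilter $\cU$ on the positive integers. By Lemma \ref{fmt} with $\Theta=1$, the sequences $u_n^W$ and $h_n$ are relatively compact in $L^1$ of a resolution. We may therefore define $T$-psh functions
$$u^{W,j}=\lim_{i\to\cU}u^W_{i-j},\qquad h^j=\lim_{i\to\cU}h_{i-j}\qquad(j\ge0).$$
These limits also hold in $L^1(\sigma)$. Indeed, by Stokes' theorem, $\int v\,\omega_n^q\wedge\omega^{k-q}\to\int v\,d\sigma$ uniformly for $T$-psh $v$. So $v\mapsto\int v\,d\sigma$ is continuous for the $L^1$ topology, and we can use the identity $|v-v'|=2\max(v,v')-v-v'$.

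\begin{proposition}\label{orbits}
Suppose that $f^{-1}(E)=E$ for all exceptional $E$. Then $\sigma$-almost all of $X$ is covered by Borel sets $\cA_E\subset X_\reg$, indexed by the exceptional subvarieties, such that:
\begin{enumerate}
\item[(a)] $u^{W,0}=0$ on $\cA_E$ whenever $W\not\supset E$;
\item[(b)] if $E\ne X$ and $\cA_E\ne\emptyset$, then $E$ is superattracting and $u^{E,0}<0$ on $\cA_E$;
\item[(c)] $h^0=0$ at $\sigma$-almost every point of $\cA_X$.
\end{enumerate}
\end{proposition}
\begin{proof}
We use repeatedly that an inequality between positive combinations of $T$-psh functions holds everywhere if it holds Lebesgue almost everywhere.

\medskip
\noindent{\bf Step I.} For $x\in X_\reg$ and $j\ge0$, consider the family consisting of $X$ and the closed sets $W$ with $u^{W,j}(x)<0$. The functions $u^{W\cap W'}$, $u^{W\cup W'}$, and $u^{f^{-1}(W)}$ are comparable to $\max(u^W,u^{W'})$, $u^W+u^{W'}$, and $u^W\circ f$ respectively. It follows that the family consists of all closed sets containing a certain irreducible set $V_j(x)$, and that $f(V_{j+1}(x))=V_j(x)$.

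The $h^j$ are bounded in $L^1(\sigma)$. By Fatou's lemma, $\sigma$-almost every $x$ satisfies
\begin{equation}\label{fatou}
\liminf_{j\to\infty}|h^j(x)|<\infty.
\end{equation}
Fix such an $x$, write $V_j=V_j(x)$ and $V=V_0$, and suppose that $\kappa=\codim V\ge1$. We will show that $V$ is exceptional and superattracting.

\medskip
\noindent{\bf Step II.} Let $\fa_j\subset\cO_{X,V_j}$ be the pullback by $f^j$ of the ideal of $V$. Take a nonzero $\gamma\in\fa_j$ and a number $M>e(\gamma)$. Let $b$ be the degree of the sections that define $u^V$. By Lemma \ref{skoda}, the form $\exp(-\frac{2b}{M}u^V\circ f^j)\,\omega^k$ is integrable near a general point of $V_j$. Passing to a log resolution, we see that its non-integrable locus is a closed set $W\not\supset V_j$, and that it becomes integrable after multiplication by $\exp(Bu^W)$ for large $B$. Pulling back by $f^{i-j}$ and using \eqref{jac}, we get
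$$\int\exp\Big(d^{i-j}\big(Bu^W_{i-j}+2Ah_{i-j}\big)-\frac{2b}{M}d^iu_i^V\Big)\omega^k\le C^i.$$
Since $C^i=e^{o(d^i)}$, it follows that
$$Bu^{W,j}+2Ah^j\le\frac{2b}{M}d^ju^{V,0}$$
almost everywhere, and hence at $x$. Now $u^{W,j}(x)=0$ and $u^{V,0}(x)<0$. By \eqref{fatou}, there are $c>0$ and an infinite set $I$ of integers such that
\begin{equation}\label{order}
e(\gamma)\ge cd^j\qquad\text{for all }j\in I\text{ and all nonzero }\gamma\in\fa_j.
\end{equation}
The multiplicity of $X$ along its subvarieties is bounded. So Theorem \ref{algebra}(a) and \eqref{samuel} give $c'>0$ such that
\begin{equation}\label{big}
\prod_{l=1}^jm_1(V_l)=m_j(V_j)\ge c'd^{\kappa j}\qquad(j\in I).
\end{equation}

\medskip
\noindent{\bf Step III.} For closed $W$, let $\rho(W)$ be the limit of $j^{-1}\#\{1\le l\le j:V_l\subset W\}$ along a nonprincipal ultrafilter on $I$. Then $\rho(W\cup W')+\rho(W\cap W')=\rho(W)+\rho(W')$ and $\rho(f^{-1}(W))=\rho(W)$.

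Choose an irreducible $E$ of least dimension with $\rho(E)>0$. We have $\rho(f^n(E))\ge\rho(E)$ for all $n$, and distinct sets $f^n(E)$ meet in $\rho$-null sets. So there are only finitely many of them, and we may assume that $f^\ell(E)=E$.

There is a residue class $l_0$ modulo $\ell$ that contains infinitely many $l$ with $V_l\subset E$. Hence $V_l\subset f^r(E)$ whenever $l+r\equiv l_0\pmod\ell$. For such $l$ and $r$, we have $m_1(V_l)=m_1(f^r(E))$ unless $V_l$ lies in a fixed closed set of dimension less than $\dim E$, and that set is $\rho$-null. Thus \eqref{big} gives $m_\ell(E)\ge d^{\kappa\ell}$.

On the other hand, \eqref{proportion} gives $m_\ell(E)\le d^{\ell\codim E}$, with equality only if $f^{-\ell}(E)=E$. Since $\codim E\le\kappa$, we conclude that $E$ is exceptional and has codimension $\kappa$. So $V_j=E$ for all $j$. By \eqref{order} and Theorem \ref{algebra}(b), $E$ is superattracting.

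Finally, let $\cA_E$ be the set of $x\in X_\reg$ that satisfy \eqref{fatou} and have $V_0(x)=E$. It is Borel because there are finitely many exceptional subvarieties. Statements (a) and (b) are now clear. On $\cA_X$ we have $V_j(x)=X$ for all $j$, so (c) follows from the identity $h^0=\sum_{j\ge1}d^{-j}u^{\Sigma,j}$ in $L^1(\sigma)$.
\end{proof}

\subsection{Superattracting subvarieties}\label{flat}

We write $R_m^t=(-\varphi_m^t)\,T^q_{\varphi_m^t}$.

\begin{proposition}\label{flatness}
Let $E$ be superattracting. Suppose that $T_{\varphi_m^t}^q\to T^q$ for every $t$, and that either $Z\cap E=\emptyset$ or $(C_q)$ holds for the pullback of $s$ to the normalization of $E$. Then for every $M$ there are a hypersurface $W\not\supset E$ of $\bP^N$ and an $\epsilon>0$ such that, for all small $\theta>0$ and all $t\ge1$,
$$\limsup_{m\to\infty}\int_{\Omega_\theta}R_m^t\wedge\omega^{k-q}\le t^{q+1}\theta^M,$$
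where $\Omega_\theta=\{x\in X:\dist(x,E)<\theta^2,\ \dist(x,W)>\theta^\epsilon\}$.
\end{proposition}
\begin{proof}
Let $e=\dim E$ and $\kappa=k-e$. Fix a large integer $M'$, and choose $j$ with $(f^j)^*\fm\subset\fm^{M'}$ in $\cO_{X,E}$.

Choose rational functions $\zeta=(\zeta_1,\dots,\zeta_e)$ and $\xi=(\xi_1,\dots,\xi_{N-e})$ on $\bP^N$ that form local coordinates at a general point of $E$, in which $E$ is given by $\xi=0$. Extend $\zeta\circ f^j$ from $X$ to rational functions $z$ on $\bP^N$ that are regular at a general point of $E$. Since $f^j|_E$ is generically \'etale, $(z,\xi)$ is also a coordinate system there.

For a general linear map $P:\bC^{N-e}\lra\bC^\kappa$, the components of $P\xi$ generate a reduction of $\fm$. Fix finitely many such maps, chosen so that each $\kappa$-dimensional subspace of $\bC^{N-e}$ is mapped injectively by one of them. Whitney's condition (a) holds along a dense Zariski open subset of $E$ (\cite{Whitney}). Near a point of this subset, each tangent space of $X_\reg$ is close, in the coordinates $(z,\xi)$, to the product of $\bC^e$ and a $\kappa$-dimensional space. So one of the maps $(z,P\xi)$ is injective on it, with a uniform lower bound.

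All of these statements hold off a hypersurface $W\not\supset E$. We enlarge $W$ so that $(\zeta,\xi)$ are coordinates at $f^j(x)$ for $x\in E\setminus W$. By the {\L}ojasiewicz inequality, the constants involved, and the inverse sizes of the neighborhoods involved, are bounded by a power of $1/\dist(\cdot,W)$. Hence we can choose $\epsilon$ so that the following hold for small $\theta$, with $\lambda=\theta^{-1/10}$, on every ball $B=B(x_0,\theta^{1/2})$ with $x_0\in E$ and $\dist(x_0,W)>\theta^\epsilon/2$.
\begin{enumerate}
\item The map $(z,\xi)$ is a $\lambda$-bi-Lipschitz chart on $B$, in which $E$ is $\{\xi=0\}$. The same is true of $(\zeta,\xi)$ on a ball containing $f^j(X\cap B)$.
\item On $X\cap B$, we have $|\xi\circ f^j|\le\lambda|\xi|^{M'}$, and $|\xi|\le\lambda|P\xi|$ for every $P$.
\item At each point of $X_\reg\cap B$, some $P$ satisfies $\omega\le\lambda^3dd^c(|z|^2+|P\xi|^2)$ on the tangent space.
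\end{enumerate}

For each $P$, put
$$U=\{x\in X\cap B:|z-z(x_0)|<\theta,\ |P\xi|<\theta\}.$$
By (1) and (2), $U$ is relatively compact in $B$. So $\theta^{-1}(z-z(x_0),P\xi)$ is a map of the kind considered in Lemma \ref{minimum}, with $U_0=E\cap U$. Its degree is at most that of the rational map $(z,P\xi)$ on $X$.

Let $G^*$ be a local potential of $T$ that vanishes at $f^j(x_0)$. We may take it to be H\"older continuous, with exponent $\alpha_0>0$ depending only on $f$ and with a uniform constant. Then $G=d^{-j}G^*\circ f^j$ is a potential of $T$ on $U$, and $|G|\le1$ for small $\theta$. Suppose that $x\in U$ and $x'\in U_0$ have the same coordinate $z$. Then $f^j(x)$ and $f^j(x')$ have the same coordinate $\zeta$, so (1) and (2) give
$$\dist(f^j(x),f^j(x'))\le\lambda^2(\lambda\theta)^{M'}\le\theta^{M'/2}.$$
Thus we may take $\delta=C\theta^{\alpha_0M'/2}$ in Lemma \ref{minimum}, with $v_m=G+\varphi_m^t$. Hypothesis (b) of that lemma is clear if $Z\cap E=\emptyset$, and otherwise follows from Lemma \ref{cap}(a) on the normalization of $E$.

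We can choose $O(\theta^{-4N})$ centers $x_0$ so that each point of $\Omega_\theta$ is within $2\theta^2$ of one of them. Such a point lies in the corresponding set $U'$ for every $P$. By (3), the upper limit in the proposition is therefore at most $Ct^{q+1}\theta^{\alpha_0M'/2-4N}$. It suffices to take $M'$ large.
\end{proof}

\subsection{Convergence in capacity}\label{capacity}

\begin{theorem}\label{capthm}
If $Z$ is $p$-admissible, then $(C_q)$ holds for all $q<p$.
\end{theorem}
\begin{proof}
We use induction on $k$ and then on $q$. The statement for $f$ follows from the statement for $f^\ell$ applied to the sections $s\circ f^r$, $0\le r<\ell$. So we may assume that $f^{-1}(E)=E$ for all exceptional $E$. By Lemma \ref{normalization} and the induction on $k$, property $(C_q)$ holds on the normalization of every exceptional $E\ne X$ that meets $Z$. By Lemma \ref{cap}(a) and the induction on $q$, we have $T^q_{\varphi_n^t}\to T^q$ for every $t$; this is trivial when $q=0$.

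Let $\nu$ be a weak limit point of the measures $\nu_n=R_n^1\wedge\omega^{k-q}$. Then $\nu\le\sigma$. By Lemma \ref{cap}(b) and Proposition \ref{orbits}, it suffices to show that $\nu(\cA_E)=0$ for each $E$. We will use the identity
\begin{equation}\label{scale}
\nu_{m+i}=d^{-(q+1)i}(f^i)^*R_m^{d^i}\wedge\omega^{k-q},
\end{equation}
letting $m\to\infty$ first and then $i\to\cU$.

\medskip
\noindent{\bf Case I: $E\ne X$.} We may assume that $\cA_E\ne\emptyset$. Since $h^0$ is finite $\sigma$-almost everywhere, it is enough to treat
$$\cA=\{x\in\cA_E:u^{E,0}(x)<-b,\ h^0(x)>-1/b\}$$
for each $b>0$. There are $b',K>0$ such that, with $\theta_i=\exp(-b'd^i)$, the inequalities
$$\dist(f^i(x),E)<\theta_i^2,\qquad J_i(x)>\theta_i^K$$
hold on $\cA$ outside a set whose $\sigma$-measure tends to zero along $\cU$.

Apply Proposition \ref{flatness} with $M=2Kk+1$. Let $O_i$ be the open set of $x\notin\bigcup_{l<i}f^{-l}(\Sigma)$ such that $f^i(x)\in\Omega_{\theta_i}$ and $J_i(x)>\theta_i^K$. By Proposition \ref{orbits}(a), we have $\sigma(\cA\setminus O_i)\to0$ along $\cU$. On $O_i$, \eqref{jac} gives $\omega\le C^i\theta_i^{-2K}(f^i)^*\omega$. Hence, by \eqref{scale},
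$$\nu(O_i)\le C^i\theta_i^{-2Kk}\limsup_m\int_{\Omega_{\theta_i}}R_m^{d^i}\wedge\omega^{k-q}\le C^i\theta_i.$$
The right-hand side tends to zero, so $\nu(\cA)=0$.

\medskip
\noindent{\bf Case II: $E=X$.} Fix a finite linear projection $\pi:X\lra\bP^k$. Put $\pi_i=\pi\circ f^i$, and let $J_i'$ be the modulus of its Jacobian on $X_\reg$. By \eqref{jac} and Proposition \ref{orbits}(a) and (c), we have $d^{-i}\log J_i'\to0$ in $\sigma$-measure on $\cA_X$ along $\cU$.

Fix $\epsilon>0$ and a smooth function $0\le\chi\le1$ with compact support in $X_\reg$. Let $\eta$ be a smooth nondecreasing function equal to $0$ on $[0,1/2]$ and to $1$ on $[1,\infty)$. Put
$$\chi_i=\chi\cdot\eta\big(e^{2\epsilon d^i}(J_i')^2\big),\qquad\beta_i=(\pi_i)_*(\chi_i\,\omega^{k-q}).$$
The degree of $\pi_i$, and its first two derivatives on the support of $\chi$, grow at most exponentially in $i$. On the support of $\chi_i$ we have $J_i'\ge e^{-\epsilon d^i}/2$. So $\beta_i$ is smooth, and
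$$\log^+\|\beta_i\|_{C^1}\le C\epsilon d^i+O(i),$$
with $C$ depending only on $k$. Also, $\beta_i$ is bounded by the positive closed current $(\pi_i)_*\omega^{k-q}$, whose mass is a constant times $d^{qi}$.

Near the support of $\chi_i$, the map $\pi_i$ is locally invertible and $(f^i)^*R_m^t\le\pi_i^*\pi_*N_q(\varphi_m^t)$. Using \eqref{scale}, Lemma \ref{bounded}, and Corollary \ref{dominated}, we obtain
\begin{equation*}
\begin{split}
\int\chi_i\,d\nu&\le d^{-(q+1)i}\limsup_m\big\langle\pi_*N_q(\varphi_m^{d^i}),\beta_i\big\rangle\\
&\le C\epsilon+O(id^{-i}),
\end{split}
\end{equation*}
with $C$ independent of $\epsilon$. Since $\chi_i\to\chi$ in $\sigma$-measure on $\cA_X$ and $\nu\le\sigma$, it follows that $\int_{\cA_X}\chi\,d\nu\le C\epsilon$. As $\epsilon$ and $\chi$ are arbitrary, $\nu(\cA_X)=0$.
\end{proof}

\subsection{Removing the truncation}\label{tails}

\begin{lemma}\label{mult}
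Let $x$ lie in no exceptional subvariety other than $X$, and let $\nu_j$ be the probability measure on $f^{-j}(x)$ with weights $d^{-kj}m_j$. Then $\int\log m_j\,d\nu_j=o(j)$.
\end{lemma}
\begin{proof}
For closed $W$, let $\rho(W)$ be the limit of $j^{-1}\sum_{l=1}^j\nu_l(W)$ along an arbitrary nonprincipal ultrafilter. We have $\rho(f^{-1}(W))=\rho(W)$ and $\rho(W)\ge d^{-k}\rho(f(W))$.

Suppose that $\rho$ is positive on some proper closed set, and let $e$ be the least dimension of such a set. Among irreducible sets of dimension $e$, the function $\rho$ attains its maximum on a finite family $\mathcal F$. For $E\in\mathcal F$, the number $\rho(f(E))$ is the sum of the values of $\rho$ on the components of $f^{-1}(f(E))$, and all these values are positive. By maximality, $f^{-1}(f(E))=E$ and $f(E)\in\mathcal F$. So $f$ permutes $\mathcal F$, and its members are exceptional. One of them contains a preimage of $x$, so one of them contains $x$. This is a contradiction.

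Thus $\sum_{l\le j}\nu_l(\Sigma)=o(j)$. The lemma follows, since
$$\int\log m_j\,d\nu_j=\sum_{l=1}^j\int\log m_1\,d\nu_l\le k\log d\sum_{l=1}^j\nu_l(\Sigma).\qedhere$$
\end{proof}

\begin{theorem}\label{energy}
If $Z$ is $p$-admissible and $q<p$, then
$$\lim_{n\to\infty}\int(-u_n)S_n^q\wedge\omega^{k-q}=0.$$
\end{theorem}
\begin{proof}
Put $r=k-q$. For $0<\epsilon<1$, the measures $S_n^q\wedge\omega^r$ and $T_{\varphi_n^1}^q\wedge\omega^r$ give the same mass to $\{u_n<-\epsilon\}$. This mass tends to zero by Theorem \ref{capthm}. So it suffices to prove the vanishing of
$$\tau=\lim_{t\to\infty}\limsup_{n\to\infty}\int(-u_n-t)_+\,S_n^q\wedge\omega^r.$$

Fix $j$. Below, $C$ is independent of $j$, while $C_j$ and $O_j$ may depend on $j$. Let $Y$ be a log resolution on which the ideal of $s\circ f^j$ becomes $\cO(-\sum b_lF_l)$. Let $\lambda_l\ge0$ be minus the logarithm of the norm of the canonical section of $\cO(F_l)$, for some smooth metric. Call $l$ \emph{large} if $b_l>d^{j/2}$, and put
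$$\lambda'=\sum_{l\text{ not large}}\lambda_l,\qquad\lambda''=\sum_{l\text{ large}}b_l\lambda_l,\qquad F''=\sum_{l\text{ large}}b_lF_l.$$
Let $\Theta=(ad^jS_j)^q$, which is smooth on $Y$, and let $\mu_n=d^{-qn}(f^n)^*\Theta\wedge\omega^r$. Each $\mu_n$ has mass $|\Theta|\le Cd^{qj}$, and we have
\begin{equation}\label{split}
-u_{n+j}\le\frac{(d^{j/2}\lambda'+\lambda'')\circ f^n+C_j}{ad^{n+j}},\qquad S_{n+j}^q\wedge\omega^r=\frac{\mu_n}{(ad^j)^q}.
\end{equation}

\medskip
\noindent{\bf Step I.} Since $\sum F_l$ has normal crossings, $\int e^{\lambda'}\Theta\wedge\omega^r$ is finite. Pulling back by $f^n$ and using \eqref{jac}, we find that $\int e^{\lambda'\circ f^n}J_n^{2r}\,d\mu_n\le C_jC^n$. Jensen's inequality, \eqref{jac}, and Lemma \ref{fmt} then give
\begin{equation}\label{small}
\begin{split}
\int\lambda'\circ f^n\,d\mu_n&\le C\sum_{l<n}\int(-u^\Sigma\circ f^l)\,d\mu_n+O_j(n)\\
&\le Cd^{qj}d^n+O_j(n).
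\end{split}
\end{equation}

\medskip
\noindent{\bf Step II.} Put $\psi=(\lambda''-td^n)_+$. For a suitable K\"ahler form $\omega_Y$ on $Y$, independent of $n$ and $t$, we have
$$dd^c\psi\ge-[F'']-\mathbf 1_{\{\lambda''\ge td^n\}}\,\omega_Y.$$
Write $\omega^r-\omega_n^r=-dd^c(g_n-\min g_n)\wedge\Xi_n$, where $\Xi_n=\sum_{b<r}\omega^b\wedge\omega_n^{r-1-b}$. Stokes' theorem gives
\begin{equation*}
\begin{split}
\int\psi\circ f^n\,d\mu_n\le{}&\int\psi\,\Theta\wedge\omega^r+Cd^{-qn}\int(f^n)^*([F'']\wedge\Theta)\wedge\Xi_n\\
&+Cd^{-qn}\int_{\{\lambda''\circ f^n\ge td^n\}}(f^n)^*(\omega_Y\wedge\Theta)\wedge\Xi_n.
\end{split}
\end{equation*}
The first term is at most $C_j$. The second is an intersection number, and is at most $Cd^nI_j$, where $I_j=\int_{F''}\Theta\wedge\omega^{r-1}$. Since $\lambda''\le C_j(1-u_j)$, Chebyshev's inequality and Lemma \ref{fmt} for $\omega_Y\wedge\Theta$ bound the third by $C_jd^n/t$. Combining this with \eqref{split} and \eqref{small}, we obtain
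\begin{equation}\label{tau}
\tau\le C\big(d^{-j/2}+d^{-(q+1)j}I_j\big).
\end{equation}

\medskip
\noindent{\bf Step III.} If $q<p-1$, then $I_j=0$. Suppose that $q=p-1$. By \eqref{segre}, a large index $l$ can contribute to $I_j$ only if $F_l$ maps onto a component $H'$ of $f^{-j}(Z)$ of codimension $p$ with $e(s\circ f^j;H')>d^{j/2}$. Moreover, $I_j$ is at most the sum of $e(s\circ f^j;H')\deg H'$ over these components.

By \eqref{samuel}, these $H'$ have $m_j(H')\ge d^{j/2}/C$. By \eqref{proportion}, it follows that
$$d^{-pj}I_j\le C\sum_{H_0}P_j(H_0),$$
where $H_0$ runs over the components of $Z$ of codimension $p$, and $P_j(H_0)$ is the proportion of the preimages under $f^j$ of a very general point of $H_0$ at which $m_j\ge d^{j/2}/C$. Since $Z$ is $p$-admissible, no $H_0$ lies in an exceptional subvariety other than $X$. So $P_j(H_0)\to0$ by Lemma \ref{mult}. Letting $j\to\infty$ in \eqref{tau} gives $\tau=0$.
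\end{proof}

\subsection{Proofs of the main theorems}\label{proofs}

\begin{theorem}\label{normal}
Let $D_i\in|L^{\otimes a_i}|$ for $1\le i\le p$, and suppose that $D_1\cap\dots\cap D_p$ is $p$-admissible. Then
$$\lim_{n\to\infty}d^{-pn}\,[(f^n)^*D_1\cdots(f^n)^*D_p]=a_1\cdots a_p\,T^p.$$
\end{theorem}
\begin{proof}
Replacing the $D_i$ with multiples, we may assume that all $a_i$ equal $a$. Let $s=(s_1,\dots,s_p)$ define them. By Theorem \ref{energy}, $dd^c(u_nS_n^q)\to0$ for $q<p$. The product with $T$ is continuous on positive closed currents, because $g$ is continuous. So \eqref{PL}, applied to $s\circ f^n$, shows by induction that $S_n^q\to T^q$ for $q<p$.

We have $S_n^p=0$, since $S_n$ is pulled back from $\bP^{p-1}$. Thus \eqref{PL} with $q=p-1$ reads
$$(ad^n)^{-p}[(f^n)^*D_1\cdots(f^n)^*D_p]=T\wedge S_n^{p-1}+dd^c(u_nS_n^{p-1}),$$
and the right-hand side tends to $T^p$.
\end{proof}

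\begin{theorem}\label{smooth}
Suppose that $X$ is smooth. Let $H$ be a $p$-admissible subvariety of pure codimension $p$, and let $\alpha$ be a smooth closed real $(p,p)$-form in the class of $H$. Then
$$\lim_{n\to\infty}d^{-pn}(f^n)^*([H]-\alpha)=0.$$
In particular, if $H$ has class $\lambda\,c_1(L)^p$, then $d^{-pn}(f^n)^*[H]$ tends to $\lambda T^p$.
\end{theorem}
\begin{proof}
We use the Green forms of logarithmic type of Gillet and Soul\'e (\cite[Theorems 1.3.5 and 2.1.4]{GS}). Their construction gives a sequence of smooth blow-ups $Y\lra X$ with centers over $H$, and a real $(p-1,p-1)$-form $\gamma$ that is smooth off $H$. The preimage of $H$ in $Y$ is a normal crossings divisor, along which $\gamma$ has at most logarithmic growth. After adding a smooth form to $\gamma$, we have $dd^c\gamma=\alpha-[H]$, and this equation is preserved by pullback under the finite flat maps $f^n$.

The variety $Y$ is the blow-up of an ideal with zero set $H$. For large $a$, the sections $s$ of $L^{\otimes a}$ lying in this ideal embed $Y$. The corresponding form $S$ is then K\"ahler on $Y$, so $\pm\gamma\le C(1-u)S^{p-1}$. For any test form $\phi$, we get
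$$\big|\langle d^{-pn}(f^n)^*([H]-\alpha),\phi\rangle\big|\le C\|\phi\|_{C^2}\int(d^{-n}-u_n)S_n^{p-1}\wedge\omega^{k-p+1}.$$
This tends to zero by Theorem \ref{energy}. For the last statement, take $\alpha=\lambda\omega^p$.
\end{proof}

\section{A counterexample}\label{counter}

Theorem \ref{normal} is false as stated if $X$ is not normal. Consider the graded ring of binary forms $P(x,y)$ with $P(1,0)=P(1,1)$. It defines the nodal curve $X$ obtained from $\bP^1$ by gluing $[1:0]$ to $[1:1]$, together with an ample line bundle $L$ of degree one. The ring is stable under $P(x,y)\mapsto P(x^2,y^2)$, so squaring induces a map $f$ of $X$ with $f^*L\cong L^{\otimes2}$.

The node is fixed and has the second preimage $[-1:1]$, so it is not exceptional. Thus the divisor $D$ of $y(x-y)$, which is supported at the node, is $1$-admissible. However, $(f^n)^*D$ is the divisor of
$$y^{2^n}(x^{2^n}-y^{2^n}).$$
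At least half of its mass stays at the node, while $T$ has no atoms. For a variety that is not normal, admissibility must therefore be tested on the normalization.

\section{Applications and further questions}\label{apps}

\subsection{Invariant subvarieties of projective space}

Theorem \ref{normal} also gives information about endomorphisms of $\bP^N$ that is not contained in \eqref{conj}. It shows that equidistribution survives intersection with an invariant subvariety, which need not be totally invariant.

\begin{cor}
Let $F$ be an endomorphism of $\bP^N$ of algebraic degree $d>1$, with Green current $T_F$. Let $V$ be an irreducible subvariety with $F(V)=V$. Let $\Lambda$ be a linear space of codimension $p$ whose preimage in the normalization of $V$ is $p$-admissible. Then
$$\lim_{n\to\infty}d^{-pn}\,[V]\wedge(F^n)^*[\Lambda]=[V]\wedge T_F^p.$$
\end{cor}
\begin{proof}
Apply Theorem \ref{normal} to the normalization of $V$ and push forward.
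\end{proof}

\subsection{Multiplicities of preimages}

For a subvariety $H$ of pure codimension $p$ in a normal $X$, put $(f^n)^*[H]=\sum m_n(H')[H']$, where $H'$ runs over the components of $f^{-n}(H)$.

\begin{cor}\label{weil}
If $H$ is $p$-admissible, then every limit point of $d^{-pn}(f^n)^*[H]$ is bounded by $CT^p$. In particular, the largest multiplicity of the cycle $(f^n)^*[H]$ at a point of $X$ is $o(d^{pn})$.
\end{cor}
\begin{proof}
There are finitely many exceptional subvarieties. Hence $p$ general divisors of large degree through $H$ have $p$-admissible intersection. By \eqref{samuel}, the intersection cycle of their pullbacks is at least $(f^n)^*[H]$, so the first claim follows from Theorem \ref{normal}. The second follows from the upper semicontinuity of Lelong numbers, since those of $T^p$ vanish.
\end{proof}

\subsection{Questions}

Our use of an ultrafilter, and the order in which we take limits in \eqref{scale}, prevent us from estimating the speed of convergence. It would be interesting to know whether the exponential rate of \cite{LYY} holds for every polarized system. One may also ask whether Theorem \ref{smooth} has an analogue for Weil cycles: if two $p$-admissible cycles of codimension $p$ on a singular $X$ are homologous, does the difference of their normalized preimages tend to zero?

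\end{document}
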